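\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bH}{\mathbf H}\newcommand{\bS}{\mathbf S}
\newcommand{\fm}{\mathfrak m}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\sing}{sing}
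\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spine}{spine}
\newcommand{\singng}{\sing_{\textnormal{non-gen}}}

\title{Mean curvature flow with generic initial data in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mean curvature flow of a generic closed embedded hypersurface in $\RR^4$ or $\RR^5$ has only multiplicity one spherical and cylindrical singularities, with no hypothesis on entropy, convexity or multiplicity. In $\RR^{n+1}$, $n\ge5$, the same holds outside a set of zero $(n-4)$-dimensional parabolic Hausdorff measure. The main step is a multiplicity one theorem for generic flows in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hypersurfaces $M(t)\subset\RR^{n+1}$ move by mean curvature flow when their normal velocity equals their mean curvature vector. A closed hypersurface develops singularities, and the motion is continued through them as a Brakke flow. Blowing up at a singular point produces a self-similarly shrinking \emph{tangent flow} \cite{Huisken}. There are many self-shrinkers, but Huisken conjectured \cite[\#8]{IlmanenProblems} that generic initial data lead only to round spheres and cylinders of multiplicity one.

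For $n=2$, Chodosh--Choi--Schulze \cite{CCS}, continuing \cite{CCMS}, proved this up to the first time that a tangent flow has higher multiplicity. Bamler--Kleiner \cite{BK} then showed that there is no such time. For $n\ge3$ the conjecture has been known only under further hypotheses, such as mean convexity or an entropy bound, which exclude multiplicity. Here we make no such hypothesis. Our main result, stated precisely in Theorem \ref{theo:main}, is the following.
\begin{quote}
\emph{The flow of a generic closed embedded hypersurface in $\RR^4$ or $\RR^5$ has only multiplicity one spherical and cylindrical singularities, for all time. In $\RR^{n+1}$, $n\ge5$, this is true outside a set of zero $(n-4)$-dimensional parabolic Hausdorff measure.}
\end{quote}
``Generic'' means almost every leaf of any local foliation. The proof also covers $\RR^3$, where it uses neither the genus nor the theorem of \cite{BK}.

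\begin{remark}
Together with the work of Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS}, this shows that a closed hypersurface in $\RR^4$ or $\RR^5$ can be perturbed so that its flow has finitely many singular points (Corollary \ref{coro:finite}).
\end{remark}

\subsection{The multiplicity one conjecture}
Ilmanen's conjecture that tangent flows of embedded flows have multiplicity one \cite[\#2]{IlmanenProblems} is open for $n\ge3$. The new ingredient of this paper is a generic form of it (Theorem \ref{theo:mult}).
\begin{quote}
\emph{In every dimension, at every point of a generic flow, and at all scales outside a set of arbitrarily small logarithmic density, the flow is modeled on a multiplicity one self-shrinker whose singular set has codimension at least seven.}
\end{quote}
Two things are not proved. For $n\ge5$ we do not show that the exceptional set in the main result is empty. At points of that set we do not exclude higher multiplicity along a sparse sequence of scales.

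\subsection{Related work}
Colding--Minicozzi \cite{CM} showed that spheres and cylinders are the only stable non-flat shrinkers. White proved that they are the only singularity models of mean convex flows \cite{WhiteSize,WhiteNature,WhiteSubsequent}. A second proof of Huisken's conjecture in $\RR^3$, also relying on \cite{BK}, is in \cite{Revisiting}.

The closest earlier work is that of Chodosh--Mantoulidis--Schulze \cite{CMS}, following \cite{CCMSlow}. They prove the conjecture in $\RR^4$ and $\RR^5$ for entropy at most $2$, and in $\RR^6$ for entropy at most that of the circle. They also show that a strong multiplicity one conjecture would remove the entropy bound in $\RR^4$ and $\RR^5$. Part 2 below follows their strategy. Its restriction to $n\le4$ has the same source as theirs: one does not know that non-flat, non-round shrinkers in $\RR^3$ have first eigenvalue below $-\frac32$.

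Evans--Spruck \cite{ES4} showed that almost every level set of the level set flow is a unit density Brakke flow. That is a statement about almost every point, and it does not control tangent flows at singularities. We use their regularization \cite{ES1}. The idea of integrating the logarithm of a separation function against the Gaussian is from \cite{BK}. Our separation function is a variant of the two-point function of Andrews \cite{Andrews,ALM}, and its gradient term goes back to Brendle \cite{Brendle}.

\subsection{Outline of generic multiplicity one}
Neighboring leaves of the foliation give a positive Jacobi field $\phi=e^w$ on each flow, and
\[
(\partial_t-\Delta)w=|A|^2+|\nabla w|^2 .
\]
By the coarea formula, $\phi$ is integrable on almost every leaf. So $w$ is at most of order $T$ on most of the flow after rescaled time $T$, and the Gaussian integral of $|A|^2+|\nabla w|^2$ over that part is $O(T)$. This takes the place of the Gauss--Bonnet formula.

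We then introduce a function $k$ which is large where the curvature is large or two sheets are close. Up to small errors, $\log k$ is a subsolution of the heat equation except on \emph{necks}, where $k$ is comparable to $|A|$. Multiplicity can therefore persist only if tiny necks carry an amount of $|A|^2$ comparable to $T$.

They do not. Most tiny necks are nearly static, so they are modeled on minimal hypersurfaces. If the model is stable, it has much more curvature at larger scales. If it is unstable, then $\phi$ grows exponentially on all of it, including its large flat part, and there the growth must be paid for by $|\nabla w|^2$. In both cases the neck carries an arbitrarily small fraction of the surrounding energy. This is Proposition \ref{prop:necks}, the central estimate of the paper.

\subsection{Outline of the application}
Let $\cZ$ be the union over all leaves of the singular points that are not spherical or cylindrical. At most scales $\cZ$ lies near the spine of a shrinker, so $\dim\cZ\le n-2$. These shrinkers are more unstable than cylinders, so the leaf parameter is H\"older on $\cZ$ with exponent greater than $2$. A Sard-type argument finishes the proof.

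\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes notation. Sections \ref{sec:minimal} and \ref{sec:limits} study the static models and their relation to the flow. Necks are estimated in Section \ref{sec:necks}, and generic multiplicity one is proved in Section \ref{sec:mult}. Sections \ref{sec:shrinkers} and \ref{sec:main} contain the application. The two-point computations are in Appendix \ref{app:two-point}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Brakke flows}
We use integral, unit-regular and cyclic Brakke flows, entropy, the backwards heat kernel $\rho_X$, and the Gaussian densities $\Theta(X,r)$ and $\Theta(X)$ as in \cite[\S2]{CCS}. For $X=(x_0,t_0)$ let $P_r(X)=B_r(x_0)\times(t_0-r^2,t_0+r^2)$. Distance, Hausdorff measure $\cH^d_P$ and dimension in spacetime are parabolic. A set of negative dimension is empty.

The rescaled flow at $X$ is $\cM^X(\tau)=e^{\tau/2}(\cM(t_0-e^{-\tau})-x_0)$. We identify tangent flows with its subsequential limits. Let $\dist$ metrize weak convergence of measures of bounded entropy. By Huisken's monotonicity formula,
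\begin{equation}\label{eq:slow}
\dist(\cM^X(\tau),\cM^X(\tau'))\to0\quad\text{as $\tau\to\infty$ with $|\tau-\tau'|$ bounded.}
\end{equation}
The \emph{generic} shrinkers are the rotations of $\mathbb S^{j}(\sqrt{2j})\times\RR^{n-j}$, $1\le j\le n$, with multiplicity one. If one tangent flow at a point is generic, all are \cite{CIM}. We write $\singng\cM$ for the set of the remaining singular points.

\subsection{Smooth flows}
A \emph{smooth flow} $N=(N_t)$ is a mean curvature flow of properly embedded hypersurfaces in $\RR^{m+1}$, $m\ge3$, with entropy at most $\Lambda$. Eventually $m=n+1$. Constants may always depend on $m$ and $\Lambda$. We write $A=-D\nu$, $\bH=H\nu$ and $\Box=\partial_t-\Delta$, and $\iint$ denotes integration in $d\cH^m\,dt$. The monotonicity formula reads
\begin{equation}\label{eq:mono}
\frac d{dt}\int\rho_X=-\int\Big|\bH+\frac{(x-x_0)^\perp}{2(t_0-t)}\Big|^2\rho_X,
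\qquad \frac d{dt}\int f\rho_X\le\int g\rho_X ,
\end{equation}
where $f\ge0$ is bounded and locally Lipschitz, $\Box f\le g$ weakly, and $g$ is bounded above.

By \cite{WhiteLocal} there are $\eps_0,c\in(0,1)$ such that, if $X\in N$ and $\Theta(X,r)\le1+\eps_0$, then $N\cap P_{cr}(X)$ is a single graph with scale-invariant bounds on all derivatives. In particular, weak convergence of smooth flows is smooth wherever the limit is smooth with multiplicity one.

For $f\ge0$ and $E\subset N$, Vitali's covering lemma and the area bound give
\begin{equation}\label{eq:vitali}
\Big|\Big\{X\in E:\iint_{P_{r'}(X)}f>\eps\, r'^m\text{ for some }r'\le r\Big\}\Big|
\le\frac{Cr^2}{\eps}\iint_{\bigcup_{X\in E}P_r(X)}f .
\end{equation}

\subsection{Stationary varifolds}
To treat minimal hypersurfaces and shrinkers together, let $\iota\in\{0,1\}$ and $\gamma=e^{-\iota|x|^2/4}$. A varifold or hypersurface is \emph{$\iota$-stationary} if it is stationary for $\int\gamma$, that is, for the metric $\gamma^{2/m}g_{\RR^{m+1}}$. Two nonzero $1$-stationary integral varifolds of finite entropy have intersecting supports; this is the Frankel property \cite[Appendix D]{CCS}. For a smooth two-sided $\iota$-stationary hypersurface $\Sigma$, possibly incomplete, define the \emph{growth rate}
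\[
\omega(\Sigma)=\sup\Big\{\int_\Sigma(|A|^2\xi^2-|\nabla\xi|^2)\gamma:\ \xi\in\Lip_c(\Sigma),\ \int_\Sigma\xi^2\gamma=1\Big\}.
\]
For a shrinker, $\omega=-\mu-\frac12$, where $\mu$ is the first eigenvalue of the $L$-operator of \cite{CM}.

\begin{theorem}[Wickramasekera {\cite[\S\S3, 18, 19]{Wic}}]\label{theo:Wic}
Consider stationary integral $m$-varifolds in a Riemannian $(m+1)$-manifold.
\begin{enumerate}
\item Suppose that $\reg V$ is stable, and that near no point is $\supp V$ a union of three or more $C^{1,\alpha}$ hypersurfaces meeting only along a common boundary. Then $\dim\sing V\le m-7$.
\item A sequence as in (1) with locally bounded mass has a subsequence converging to some $V$ with $\dim\sing V\le m-7$. Away from $\sing V$ the convergence is smooth, possibly with multiplicity.
\item If $\cH^{m-1}(\supp V\cap\supp V')=0$, then the two supports are disjoint.
\end{enumerate}
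\end{theorem}

\part{Multiplicity one for generic flows}

\section{Hypersurfaces with finite growth rate}\label{sec:minimal}

\begin{definition}[Polar boundary]
Let $\Sigma$ be a smooth embedded hypersurface of locally finite area in an open set $U$. It has \emph{polar boundary} in $U$ if there are locally Lipschitz $\chi_i:\Sigma\to[0,1]$, with supports closed in $U$, such that $\chi_i\to1$ pointwise and $\int_{\Sigma\cap K}|\nabla\chi_i|^2\to0$ for each compact $K\subset U$.
\end{definition}

\begin{lemma}[Regularity]\label{lemm:polar}
Let $\Sigma$ be $\iota$-stationary, with polar boundary in $U$ and $\omega(\Sigma)<\infty$. Then the multiplicity one varifold $|\Sigma|$ is $\iota$-stationary in $U$,
\[
\dim\sing|\Sigma|\le m-7,\qquad\text{and}\qquad\cH^{m-1}(U\cap\overline\Sigma\setminus\Sigma)=0 .
\]
\end{lemma}
\begin{proof}
Multiplying test objects by $\chi_i$ shows that $|\Sigma|$ is stationary, and that the inequality defining $\omega$ holds for all $\xi\in\Lip_c(U)$. By the constancy theorem, $\Sigma$ has full measure in $\reg|\Sigma|$. The functions $1-\chi_i$ then show that $\reg|\Sigma|\setminus\Sigma$ has zero capacity, so it is $\cH^{m-1}$-null.

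On a bounded part of $U$, the second variation is bounded below by a constant times the squared $L^2$ norm of the variation. A short interval $I$ has a large first Dirichlet eigenvalue, so $|\Sigma|\times I$ is stable there for the product metric. It has no junction of the kind excluded in Theorem \ref{theo:Wic}(1). Indeed, on a sheet of such a junction the $\chi_i$ would vanish along the boundary and converge to $1$ in $W^{1,2}$, contrary to the trace theorem. Thus $\dim(\sing|\Sigma|\times I)\le m-6$.
\end{proof}

\begin{lemma}[Nearly stable models]\label{lemm:stable}
For each $\sigma>0$ there is $K\geq1$ with the following property. If $\Sigma$ is minimal with polar boundary in $B_3$, entropy at most $\Lambda$, and $\omega(\Sigma)\le1$, then
\[
\int_{B_1\cap\{|A|\ge K\}}|A|^2\le\sigma\int_{B_2\cap\{K^{-1}\le|A|\le K\}}|A|^2 .
\]
\end{lemma}
\begin{proof}
Take counterexamples $\Sigma_j$ with $K_j\to\infty$. As above, Theorem \ref{theo:Wic}(2) applies to $|\Sigma_j|\times(-1,1)$, and we obtain a limit $V$ of $|\Sigma_j|$. If $A\equiv0$ on $\reg V\cap B_2$, then $V$ is a union of disjoint hyperplanes in $B_2$. The convergence is then smooth there, and the left side vanishes for large $j$.

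Otherwise the right side is bounded below. Cover $\sing V\cap\overline B_1$ by finitely many balls with radii $r_i$, with $\sum r_i^{m-2}$ as small as we like. Since $\omega\le1$, the integral of $|A_{\Sigma_j}|^2$ over these balls is at most $C\sum r_i^{m-2}$. On the rest of $\overline B_1$ the curvatures are uniformly bounded. So the left side tends to zero, a contradiction.
\end{proof}

\begin{lemma}[Unstable models]\label{lemm:unstable}
For each $\sigma>0$ there is $C_\sigma$ with the following property. Let $V$ be a stationary integral varifold in $\RR^{m+1}$ with entropy at most $\Lambda$. Let $\Sigma\subset\reg V$ be open and two-sided, with $0<\omega(\Sigma)<\infty$. Then
\[
\int_\Sigma|A|^2\xi^2\le C_\sigma\int_\Sigma|\nabla\xi|^2+\sigma\,\omega(\Sigma)\int_\Sigma\xi^2\qquad\text{for all }\xi\in\Lip_c(\Sigma).
\]
\end{lemma}
\begin{proof}
Scale so that $\omega=1$. For a unit vector $e$ let $g_e=(1-(\nu\cdot e)^2)^{1/2}$. Since $\Delta\nu=-|A|^2\nu$ and $A$ is trace-free,
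\[
\tfrac12\Delta g_e^2-|\nabla g_e|^2\ge\tfrac1m|A|^2-|A|^2g_e^2\quad\text{a.e.}
\]
Testing with $g_e\xi$, as in \cite{SchoenSimon}, gives $\frac1m\int|A|^2\xi^2\le\int g_e^2(|\nabla\xi|^2+\xi^2)$.

Take a partition of unity $\sum\zeta_\alpha^2=1$, with bounded gradients, subordinate to unit balls $B^\alpha$ of bounded overlap. Let $e_\alpha$ minimize $\int_{B^\alpha}g_e^2\,d\|V\|$, and put $G=\sum g_{e_\alpha}^21_{B^\alpha}\le C$. Applying the last inequality to each $\zeta_\alpha\xi$, we get
\begin{equation}\label{eq:tilt}
\int|A|^2\xi^2\le C\int|\nabla\xi|^2+C\int G\xi^2 .
\end{equation}

We claim that $\delta(R):=\sup_{V,x}R^{-m}\int_{B_R(x)}G\,d\|V\|$ tends to $0$ as $R\to\infty$. Given $V_j$, $x_j$ and $R_j\to\infty$, Allard's compactness theorem gives a subsequence of $R_j^{-1}(V_j-x_j)$ converging as varifolds to an integral $V_\infty$. Choose a continuous matrix-valued $\Pi$ with $\int_{B_3}|\nu\otimes\nu-\Pi|^2d\|V_\infty\|<\eps$. For large $j$ the same bound holds on $B_2$ for the rescaled $V_j$. On each rescaled ball $B^\alpha$, with center $y$, compare $e_\alpha$ with an $e$ for which $e\otimes e$ is closest to $\Pi(y)$. Then $g_e\le2|\nu\otimes\nu-\Pi(y)|$. These balls have radius $1/R_j$, so the normalized integral of $G$ is at most $C\eps+o(1)$. This proves the claim.

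Finally take a partition of unity $\sum\zeta^2=1$ at scale $R$. H\"older's inequality and the Michael--Simon inequality \cite{MS} give
\[
\int G\xi^2\le C\big(\delta(R)R^m\big)^{2/m}\sum_\zeta\int|\nabla(\zeta\xi)|^2\le C\delta(R)^{2/m}\int\big(R^2|\nabla\xi|^2+\xi^2\big).
\]
Insert this in \eqref{eq:tilt} and take $R$ large.
\end{proof}

\section{The separation function and stationary limits}\label{sec:limits}

\subsection{The separation function}
Given a smooth flow and a constant $k_0>0$, define
\begin{equation}\label{eq:k}
k^\pm(x,t)=\max\Big\{k_0,\ \sup_{y\in N_t\setminus\{x\}}\frac{\pm2\,(y-x)\cdot\nu(x)}{|y-x|^2+((y-x)\cdot\nu(x))^2}\Big\}.
\end{equation}
Put $k=k^++k^-$ and $\ell=\log k$. Under dilations, $k_0$ is scaled like a curvature. Note that
\begin{equation}\label{eq:balls}
|A|\le\sqrt m\,k,\qquad|(y-x)\cdot\nu(x)|\le k(x,t)\,|y-x|^2\quad\text{for }y\in N_t .
\end{equation}
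Thus $k^\pm$ are defined by touching ellipsoids, where \cite{Andrews} uses balls. This change gives the small factor $|A|/k$ in the next inequality, which is proved in Appendix \ref{app:two-point}.

\begin{proposition}[Evolution of the separation]\label{prop:k}
The function $\ell$ is locally semiconvex, and weakly
\[
\Box\ell\le C\frac{|A|^3}{k}-\frac19|\nabla\ell|^2 .
\]
\end{proposition}

In Part 1, each smooth flow also comes with a positive solution $\phi$ of $\Box\phi=|A|^2\phi$. We set
\[
w=\log\phi,\qquad\cE=|A|^2+|\nabla w|^2=\Box w,\qquad\cF=\cE+|\nabla\ell|^2 .
\]
A point $X\in N$ is \emph{$(\eps,r)$-tame} if $\iint_{P_{r'}(X)}H^2\le\eps\,r'^m$ for all $r'\le r$.

\begin{lemma}[Regularity at tame points]\label{lemm:tame}
There are $\eps_1,c>0$ such that, if $X$ is $(\eps_1,r)$-tame and $k(X)\le1/r$, then $N\cap P_{cr}(X)$ is a single graph with scale-invariant bounds on all derivatives.
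\end{lemma}
\begin{proof}
Let $r=1$. It suffices to show that $\Theta(X,c)\le1+\eps_0$. If this fails along a sequence with $\eps_1,c\to0$, there are $r_j\to0$ with $\Theta(X_j,r_j)=1+\eps_0$. Dilate by $1/r_j$ about $X_j$. Then $\iint H^2\to0$ on compact sets, so all time slices converge to one stationary integral varifold. By \eqref{eq:balls} it lies in a hyperplane through the origin. By the constancy theorem its Gaussian area is an integer, whereas it equals $1+\eps_0$.
\end{proof}

\subsection{Stationary limits}
Let $N^j$ be smooth flows ($\iota=0$) or rescaled smooth flows ($\iota=1$), defined for $|t|\le4T_j$ with $T_j\to\infty$. Their normal velocity is $\bS=\bH+\frac\iota2x^\perp$, and
\begin{equation}\label{eq:w}
\partial_tw=\gamma^{-1}\Div(\gamma\nabla w)+\cE .
\end{equation}
We call $N^j$ a \emph{stationary sequence} if the numbers $k_0$ converge uniformly to a limit in $[0,\infty)$, and $T_j\iint_{B_R}|\bS|^2\to0$ for every $R$.

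We have $\frac d{dt}\int f\gamma=\int(Df\cdot\bS-f|\bS|^2)\gamma$. So along a subsequence $N_t^j$ converges, uniformly in $t$, to an $\iota$-stationary integral varifold $V$. Let $\cR$ be the set where $V$ is smooth with multiplicity one. On compact subsets of $\cR$ the convergence is smooth, uniformly for $|t|\le3T_j$. There we regard functions on $N^j_t$ as functions on $\cR$.

Assume that $V$ does not lie in a hyperplane. The slices converge to $\supp V$ in the local Hausdorff sense. So $k_j$ converges locally uniformly on $\cR$ to the positive, locally Lipschitz function $k$ given by \eqref{eq:k} for $\supp V$. Moreover,
\begin{equation}\label{eq:proper}
\{x\in\cR:\ k(x)\le K,\ |x|\le K\}\ \text{ is compact for every }K .
\end{equation}
To see this, let $x$ be in this set and let $X_j\to(x,0)$. Then $X_j$ is $(\eps_1,r(K))$-tame for large $j$, after undoing the rescaling if $\iota=1$. This follows from $|\bH|\le|\bS|+|x|/2$, using smooth convergence at very small radii and $\iint|\bS|^2\to0$ at the others. Lemma \ref{lemm:tame} gives $B_{c(K)}(x)\cap\supp V\subset\cR$, and \eqref{eq:proper} follows.

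For $W\ge1$ put $\theta=(1+\ell^2/W^2)^{-1}$.

\begin{proposition}[Structure of stationary limits]\label{prop:limit}
In this setting, let $U$ be a ball or $\RR^{m+1}$, let $\Sigma$ be a component of $\cR\cap U$, and let $a_j/T_j\to\infty$. Assume that
\begin{enumerate}
\item[(a)] $w_j(x_j,t_j)\le a_j$ for some $|t_j|\le T_j$ and some $x_j$ converging to a point of $\Sigma$;
\item[(b)] $T_j^{-1}\int_{-3T_j}^{3T_j}\int_{U\cap B_R\cap\{w_j\le2a_j\}}\theta_j\cF_j$ is bounded for every $R$.
\end{enumerate}
Then the following hold along a subsequence.
\begin{enumerate}
\item For each compact $\Omega\subset\Sigma$, we have $w_j\le2a_j$ on $\Omega\times[-2T_j,2T_j]$ for large $j$.
\item The functions $T_j^{-1}\int_{-2T_j}^{2T_j}\cF_j\,dt$ converge weakly to a Radon measure $\fm$ on $\Sigma$, and $\fm\ge(|A|^2+|\nabla\ell|^2)\cH^m$.
\item $\omega(\Sigma)\int\xi^2\gamma\le\int|\nabla\xi|^2\gamma+\int\xi^2\gamma\,d\fm$ for all $\xi\in\Lip_c(\Sigma)$. In particular $\omega(\Sigma)<\infty$.
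\item $\Sigma$ has polar boundary in $U$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Omega\subset\Sigma$ be a compact connected smooth domain with $\lim x_j$ in its interior. On $\Omega$, equation \eqref{eq:w} becomes
\begin{equation}\label{eq:w-graph}
\partial_tw_j=\gamma^{-1}\Div(\gamma\,\mathsf a_j\nabla w_j)+\mathsf b_j\cdot\nabla w_j+\cE_j,
\end{equation}
where $\mathsf a_j\to\mathrm{Id}$ and $\mathsf b_j\to0$ uniformly.

(1) The Harnack inequality for $\phi_j$ gives $w_j(x,t)\le w_j(y,t')+C_\Omega(t'-t)$ for $x,y\in\Omega$ and $t'\ge t+1$. By (a), $w_j\le1.1a_j$ on $\Omega$ at time $-\frac52T_j$. If (1) fails, then $w_j\ge1.9a_j$ on $\Omega$ at time $\frac52T_j$. Choose $h$ with $0\le h'\le1$ and $|h''|\le1$, equal to $0$ below $1.1a_j$ and to $a_j/2$ above $1.9a_j$. For a fixed nonzero $\xi\in\Lip_c(\Omega)$, equation \eqref{eq:w-graph} gives
\[
\frac d{dt}\int\xi^2h(w_j)\gamma\le C\int_{\Omega\cap\{w_j\le2a_j\}}(1+\cE_j).
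\]
Since $\theta_j$ is bounded below on $\Omega$, (b) yields $a_j\le CT_j$, a contradiction.

(2) This follows from (1), (b), and lower semicontinuity of the Dirichlet integral.

(3) Let $\xi_1,\xi_2\in\Lip_c(\Omega)$ satisfy $\int\xi_i^2\gamma=1$, and put $I_i(t)=\int\xi_i^2w_j\gamma$. Up to errors $o(1)\int_\Omega(1+\cE_j)$, we have $I_i'=\int(\xi_i^2\cE_j-2\xi_i\nabla\xi_i\cdot\nabla w_j)\gamma$. Hence, up to the same errors,
\[
I_1'\ge\int(|A|^2\xi_1^2-|\nabla\xi_1|^2)\gamma,\qquad I_2'\le\int(2\xi_2^2\cE_j+|\nabla\xi_2|^2)\gamma .
\]
The Poincar\'e inequality gives $|I_1-I_2|\le C\|\nabla w_j\|_{L^2(\Omega)}$. By (2), the right side is bounded independently of $j$ at some $t_-\in[-2T_j,-T_j]$ and some $t_+\in[T_j,2T_j]$. Average $I_1'-I_2'$ over $[t_-,t_+]$ and let $j\to\infty$:
\[
\int(|A|^2\xi_1^2-|\nabla\xi_1|^2)\gamma\le\int|\nabla\xi_2|^2\gamma+\int\xi_2^2\gamma\,d\fm .
\]
As $\Sigma$ is connected, we may take the supremum over all $\xi_1$.

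(4) By (1), (2) and (b), $\int_{\Sigma\cap B_R}|\nabla\ell|^2/(1+\ell^2)<\infty$. Take $\chi_i=\min\{1,(i-\operatorname{arcsinh}\ell)_+\}$. Its support is closed in $U$ by \eqref{eq:proper}.
\end{proof}

\section{Necks carry little energy}\label{sec:necks}

\begin{proposition}[Neck estimate]\label{prop:necks}
For each $\sigma\in(0,1)$ there are $W,r,T_*\ge1$, $R\ge4(r+T_*)$ and $\eps>0$ with the following property. Let $N$ be a smooth flow defined for $|t|\le2R^2$, and let $a\ge R$. Let $\cC$ be the set of $(\eps,R)$-tame points at which
\[
|A|\ge\sigma k,\qquad|\ell|\le W,\qquad w\le a .
\]
Write $\cB=B_r\times[-T_*,T_*]$ and $3\cB=B_{3r}\times[-3T_*,3T_*]$. Then
\begin{equation}\label{eq:necks}
\iint_{\cC\cap\cB}|A|^2\le\sigma\iint_{3\cB\cap\{w\le2a\}}\Big(\theta\cF+|A|^21_{\{|\log|A||<2W\}}\Big).
\end{equation}
\end{proposition}
\begin{proof}
Let $\sigma'$ be a small dimensional multiple of $\sigma$. Take $K$ and $C_{\sigma'}$ from Lemmas \ref{lemm:stable} and \ref{lemm:unstable}, applied with $\sigma'$. Choose $W$ large, with $e^W>2mK^2/\sigma$ and $(1+C_{\sigma'})/W^2\le\sigma'$. Set $r_1=Ke^W/\sigma$. The radius $r\ge2r_1$ is fixed in Case 2 below, in terms of these constants only.

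Suppose that \eqref{eq:necks} fails for flows $N^j$ with $T_*=T_j\to\infty$, $R=T_j^2$ and $\eps=R^{-m-1}$. Then $\cB$ contains a point of $\cC$, so a subsequence of $N^j$ is a stationary sequence with $\iota=0$. The left side of \eqref{eq:necks} is $O(T_j)$ because $|A|\le\sqrt m\,e^W$ on $\cC$. Hence so is the right side, which gives hypothesis (b) of Proposition \ref{prop:limit} for $U=B_{3r}$.

By Lemma \ref{lemm:tame}, the spatial limit points of $\cC\cap\cB$ lie in
\[
\cC_\infty=\{x\in\cR\cap\overline B_r:\ |\ell|\le W,\ |A|\ge\sigma e^{-W}\}.
\]
In particular $V$ does not lie in a hyperplane. By \eqref{eq:proper}, $\cC_\infty$ is compact, so it meets finitely many components of $\cR\cap B_{3r}$. Let $\Sigma_1,\dots,\Sigma_p$ be those containing limit points. After passing to a subsequence, each of them satisfies hypothesis (a). Put
\[
\Gamma_i=\int_{\Sigma_i\cap\cC_\infty}|A|^2,\qquad E_i=\int_{\Sigma_i}\theta\,d\fm+\int_{\Sigma_i\cap\{|\log|A||<2W\}}|A|^2 .
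\]
The derivative bounds of Lemma \ref{lemm:tame} give $E_i\ge c_0>0$, where $c_0$ depends on $W$ and $\sigma$ but not on $r$.

Divide \eqref{eq:necks} by $T_j$. The upper limit of the left side is at most $2\sum\Gamma_i$. By Proposition \ref{prop:limit}(1), the lower limit of the right side is at least $\sigma\sum E_i$. So we reach a contradiction once we show that $\Gamma_i\le\frac\sigma4E_i$. We drop the index $i$.

\emph{Case 1: $\omega(\Sigma)\le r_1^{-2}$.} Cover $\overline B_r$ by balls of radius $r_1$, centered in $\overline B_r$, whose doubles have bounded overlap. We have $|A|\ge K/r_1$ on $\cC_\infty$, and
\[
[1/(Kr_1),K/r_1]\subset(e^{-2W},e^{2W}).
\]
By Proposition \ref{prop:limit}(4), Lemma \ref{lemm:stable} applies at scale $r_1$. It gives $\Gamma\le C(m)\sigma'E$.

\emph{Case 2: $\omega(\Sigma)>r_1^{-2}$.} Let
\[
\chi=\min\{1,(2-|\ell|/W)_+\},\qquad\zeta=\min\{1,(2-|x|/r)_+\}^m,\qquad\xi=\chi\zeta .
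\]
Then $\xi\in\Lip_c(\Sigma)$ by \eqref{eq:proper}, $\xi=1$ on $\Sigma\cap\cC_\infty$, and $\theta\ge\frac15$ on $\supp\xi$. Young's inequality gives
\[
|\nabla\zeta|^2\le(Wr_1)^{-2}\zeta^2+C(W,r_1)\,r^{-2m}.
\]
Fix $r$ so large that the integral of the last term over $\Sigma\cap B_{2r}$ is at most $c_0/W^2$. Write $Y=\omega(\Sigma)\int\xi^2$. By parts (2) and (3) of Proposition \ref{prop:limit},
\[
\int|\nabla\xi|^2\le\frac{12E+2Y}{W^2},\qquad Y\le\int|\nabla\xi|^2+5E .
\]
As $W$ is large, $Y\le6E$ and $\int|\nabla\xi|^2\le24E/W^2$. Lemma \ref{lemm:unstable} now gives
\[
\Gamma\le\int|A|^2\xi^2\le30\sigma'E .\qedhere
\]
\end{proof}

\section{Generic multiplicity one}\label{sec:mult}

Let $n\ge2$. Let $u_0\in C^\infty(\RR^{n+1})$ be such that $\{|u_0|\le2\}$ is compact and contains no critical point. The hypersurfaces $M_s=\{u_0=s\}$, $|s|<1$, form a \emph{local foliation}. Every closed embedded hypersurface is the leaf $M_0$ of one.

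\begin{definition}[Almost smooth shrinkers]
A $1$-stationary $n$-varifold $V$ in $\RR^{n+1}$ of finite entropy is \emph{almost smooth} if it has multiplicity one, $\reg V$ is connected and two-sided, $\dim\sing V\le n-7$, and $\omega(\reg V)<\infty$.
\end{definition}

The \emph{lower density} of a set $E\subset\RR$ is $\liminf_{T\to\infty}|E\cap[0,T]|/T$.

\begin{theorem}[Generic multiplicity one]\label{theo:mult}
For almost every $s$ there is a cyclic unit-regular integral Brakke flow $\cM_s$ starting from $M_s$ with the following property. For every $X\in\sing\cM_s$ and $\sigma>0$ there is a compact set $\cK$ of almost smooth tangent flows at $X$ such that, for every $\delta>0$, the set
\[
\{\tau:\ \dist(\cM_s^X(\tau),\cK)<\delta\}
\]
has lower density at least $1-\sigma$.
\end{theorem}

\subsection{Construction of the flows}
Compose $u_0$ with a smooth nondecreasing function which is the identity on $[-1,1]$ and locally constant outside $(-\frac32,\frac32)$. We keep the name $u_0$. By \cite[\S4]{ES1}, the problem
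\[
\partial_tu^\eps=\Big(\delta_{ij}-\frac{u^\eps_iu^\eps_j}{\eps^2+|Du^\eps|^2}\Big)u^\eps_{ij},\qquad u^\eps(\cdot,0)=u_0,
\]
has smooth solutions with uniformly bounded gradient. As $\eps\to0$ they converge locally uniformly to the level set solution $u$.

Let $m=n+1$ and $U^\eps=u^\eps-\eps x_{n+2}$, and fix $C_0\ge|DU^\eps|$ for $\eps\le1$. The sets $N^{\eps,s}_t=\{U^\eps(\cdot,t)=s\}$ are entire graphs in $\RR^{m+1}$ moving by mean curvature. For fixed $\eps$ they have bounded slope and curvature. Their entropy is bounded independently of $\eps$ and $s$. Indeed, in fixed coordinates adapted to the foliation, the initial graph is the product of a leaf with a monotone curve, together with horizontal pieces.

We take $k_0=1$ and $\phi=C_0/|DU^\eps|\ge1$. This is a constant multiple of the vertical component of $\nu$, so $\Box\phi=|A|^2\phi$. By the coarea formula,
\[
\int_{-1}^1\iint_{N^{\eps,s}}\phi\,e^{-|x|^2-t}\,ds\le C .
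\]
By Fatou's lemma, for almost every $s$ there are $\eps_j\to0$ such that $N^j=N^{\eps_j,s}$ satisfies
\begin{equation}\label{eq:generic}
\sup_j\iint_{N^j}\phi\,e^{-|x|^2-t}<\infty .
\end{equation}
This is the only use of genericity in Part 1.

Fix such an $s$. A subsequence of $N^j$ converges to an integral Brakke flow starting from $M_s\times\RR$, which is unit-regular and cyclic \cite{WhiteLocal,WhiteCyclic}. For $e=e_{n+2}$ we have $|\nu\cdot e|=\eps_j\phi/C_0$, so $\nu\cdot e\to0$ in $L^2_{\rm loc}$ by \eqref{eq:generic}. Thus for every test function $f$,
\[
\iint D_ef=\iint(D_\nu f-fH)\,\nu\cdot e\to0 .
\]
So the limit has the form $\cM_s\times\RR$, after modification at countably many times (cf.\ \cite[\S8]{Ilmanen}). We avoid those times when passing to limits. This defines $\cM_s$, and $\supp\cM_s\subset\{u=s\}$.

\subsection{The energy bound}
Fix $X\in\sing\cM_s$, viewed as a point with $x_{n+2}=0$. Translate it to the spacetime origin, and write $\rho=\rho_X$ and $t=-e^{-\tau}$. From now on constants $C$ may depend on $u_0$.

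\begin{lemma}[Energy bound]\label{lemm:energy}
On $N^j$ we have $0\le\ell\le C(1+w)$. For all $a\ge1$,
\[
\iint_{\{t<0,\ w\le4a\}}\cF\rho\le Ca .
\]
\end{lemma}
\begin{proof}
At the initial time $|D^2U^\eps|\le C$. So $|DU^\eps(x)\cdot(y-x)|\le C|y-x|^2$ for $x,y$ on the same level set, and $k\le C\phi$. Let $v=C_1(1+w)-\ell$. If $C_1$ is large, then $v\ge w$ initially, and Proposition \ref{prop:k} gives $\Box(v-w)\ge0$ and $\Box v\ge\frac19\cF$. These functions are bounded for each $j$. So $w\le v\le C_1(1+w)$ at all times, by the maximum principle. Now apply \eqref{eq:mono} to $(6C_1a-v)_+$.
\end{proof}

\subsection{The separation is bounded at most scales}
Let $\varrho=|t|\,(|x|^2+4m|t|)^{-1/2}$. From $\Box|x|^2=-2m$ we get
\begin{equation}\label{eq:varrho}
\Box\log\varrho\le-\frac1{4|t|},\qquad|\nabla\log\varrho|^2\le\frac1{|t|}.
\end{equation}
On $P_{\varrho(Y)}(Y)$, both $\rho$ and $\varrho$ are within a factor $C(m)$ of their values at $Y$. Also $|\bH|\le|\bS|+1/\varrho$, where now $\bS=\bH+x^\perp/(2|t|)$.

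\begin{proposition}[Bounded separation]\label{prop:most}
For each $\sigma\in(0,1)$ there are $b$, $\tau_1$ and $C'$ such that, for all large $T$ and $a=mT$,
\[
\limsup_{j\to\infty}\int_{\tau_1}^T\int_{N^j_t\cap(\{k\varrho>b\}\cup\{w>a\})}\rho\ d\tau\le C\sigma T+C' .
\]
The constant $C$ is independent of $\sigma$.
\end{proposition}
\begin{proof}
Constants $C'$ may depend on everything except $T$ and $j$. By \eqref{eq:generic}, the set $\{w>a\}$ contributes at most $C'e^{-a}e^{(m/2+1)T}\le C'$.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $b\ge1$ put
\[
f=\chi(w/a)\,\big(\log(k\varrho/b)\big)_+ .
\]
By Lemma \ref{lemm:energy}, the second factor is at most $C(1+w)$. Proposition \ref{prop:k}, \eqref{eq:varrho} and $\chi'\Box w\le0$ give
\[
\Box f\le\chi\,1_{\{k\varrho>b\}}\Big(C\frac{|A|^3}k-\frac1{4|t|}\Big)+\frac Ca\,1_{\{w\le2a\}}\Big(\cF+\frac1{|t|}\Big).
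\]
Since $f\le C\phi$, \eqref{eq:generic} provides a time $\tau\in[\tau_1-1,\tau_1]$ at which $\int f\rho\le C'$. Integrate \eqref{eq:mono} from that time to $T$. Where $|A|<\sigma k$ we have $|A|^3/k\le\sigma|A|^2$. So Lemma \ref{lemm:energy} gives
\begin{equation}\label{eq:most}
\int_{\tau_1}^T\int_{\{k\varrho>b,\ w\le a\}}\rho\,d\tau\le C'+C\sigma a+C\iint_{\cD}|A|^2\rho,
\end{equation}
where
\[
\cD=\{\tau_1-1\le\tau\le T,\ \ k\varrho>b,\ \ |A|\ge\sigma k,\ \ w\le2a\}.
\]

Take the constants of Proposition \ref{prop:necks}. For integers $i\ge0$ let
\[
\cD_i=\cD\cap\{|\ell-2Wi|\le W\},\qquad\delta_i=e^{-2Wi}.
\]
At most $Ca$ of these sets are nonempty, since $\ell\le Ca$ on $\cD$. On $\cD_i$ we have $\delta_i\le e^W\varrho/b$. So by choosing $b$ large we make $R\delta_i/\varrho$ as small as we like there.

Consider first the points of $\cD_i$ which are $(\eps,R\delta_i)$-tame. Cover them by translates of the box $\cB$, parabolically scaled by $\delta_i$, whose triples have overlap at most $C(m)$. On each triple, $\rho$ is constant up to a factor $C(m)$. Proposition \ref{prop:necks}, rescaled and with $2a$ in place of $a$, bounds the contribution of these points by
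\[
C\sigma\iint_{\{w\le4a\}}\Big(\frac{\cF}{1+(\ell/W-2i)^2}+|A|^21_{\{|\log|A|-2Wi|<2W\}}\Big)\rho .
\]
The sum of the brackets over $i$ is at most $C\cF$. By Lemma \ref{lemm:energy}, the tame points contribute at most $C\sigma a$ in total.

At any other point $Y\in\cD_i$ we have $\iint_{P_{r'}(Y)}|\bS|^2>\frac\eps4r'^m$ for some $r'\le R\delta_i$. This is because $H^2\le2|\bS|^2+2\varrho^{-2}$ and $r'/\varrho$ is small. Also $|A|^2\le me^{2W}\delta_i^{-2}$ on $\cD_i$. By \eqref{eq:vitali}, applied where $\rho$ has a fixed dyadic size, these points contribute at most $C(\sigma)\iint|\bS|^2\rho$ for each $i$. The integral is over $\tau_1-2\le\tau\le T+1$. By \eqref{eq:mono}, its upper limit as $j\to\infty$ is at most
\[
\Theta_{\cM_s}(X,e^{-(\tau_1-3)/2})-\Theta_{\cM_s}(X).
\]
Choose $\tau_1$ so that this is at most $\sigma/C(\sigma)$, and sum over $i$. Altogether $\limsup_j\iint_\cD|A|^2\rho\le C\sigma a$, and \eqref{eq:most} finishes the proof.
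\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:mult}]
We pass to the rescaled flows of $N^j$ at $X$. Fix $\sigma$, and take $b$ from Proposition \ref{prop:most}. For $h\ge1$, call $\tau$ \emph{$h$-good} if, for some $a\ge h^2$ and infinitely many $j$,
\begin{equation}\label{eq:good}
\frac1h\int_{\tau-3h}^{\tau+3h}\int_{\{w\le2a\}}\cF\gamma\le\frac1\sigma,
\qquad
\int_\tau^{\tau+1}\int_{\{w\le a,\ k\le b\sqrt{|x|^2+4m}\}}\frac{\gamma}{(4\pi)^{m/2}}\ge\frac12 .
\end{equation}
Fix $h$ and a large $T$, and let $a=mT$. For large $j$ the Gaussian areas on $[\tau_1,T]$ exceed $\frac34$. By Lemma \ref{lemm:energy}, Proposition \ref{prop:most} and Chebyshev's inequality, \eqref{eq:good} then fails on a subset of $[0,T]$ of measure at most $C\sigma T+O(1)$. By Fatou's lemma, the $h$-good times have lower density at least $1-C\sigma$.

Let $\cK_h$ be the set of limits of $\cM_s^X(\tau)$ along $h$-good times tending to infinity. Let $\cK$ be the set of limits of sequences $V_i\in\cK_{h_i}$ with $h_i\to\infty$. This is a compact set of tangent flows. Given $\delta$, the set $\cK_h$ lies within $\delta/2$ of $\cK$ for large $h$. So every large $h$-good time satisfies $\dist(\cM_s^X(\tau),\cK)<\delta$. After renaming $\sigma$, it remains to show that each $V\in\cK$ is almost smooth.

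Choose $h_i\to\infty$, then $h_i$-good times $\tau_i$ very large, and then $j_i$ very large with \eqref{eq:good}. By \eqref{eq:mono} we can arrange that the rescaled flows of $N^{j_i}$, shifted by $\tau_i$, form a stationary sequence with $\iota=1$, $T_i=h_i$ and limit $V\times\RR$.

By \eqref{eq:good}, there is a set of definite measure in a fixed $B_K\times[0,1]$ on which $w\le a_i$ and $k$ is bounded. By \eqref{eq:vitali} with $f=|\bS|^2$, for large $i$ it contains a point to which Lemma \ref{lemm:tame} applies at a fixed scale. These points subconverge to a point of a component $\Sigma$ of $\cR$. Since $\cR\neq\emptyset$ and $X$ is singular, $V\times\RR$ does not lie in a hyperplane. Proposition \ref{prop:limit}, with $U=\RR^{m+1}$, shows that Lemma \ref{lemm:polar} applies to $\Sigma$.

The difference $V\times\RR-|\Sigma|$ is therefore a $1$-stationary integral varifold. Its support misses $\Sigma$, so it meets $\overline\Sigma$ in an $\cH^{m-1}$-null set. By Theorem \ref{theo:Wic}(3) and the Frankel property, the difference vanishes. Hence $V$ has multiplicity one and $\reg V\times\RR=\Sigma$. It follows that $\dim\sing V\le n-7$ and $\omega(\reg V)=\omega(\Sigma)<\infty$.
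\end{proof}

\part{Application to Huisken's conjecture}

\section{Almost smooth self-shrinkers}\label{sec:shrinkers}

Call an almost smooth shrinker \emph{non-generic} if it is neither generic nor a hyperplane. On its regular part let $J=\Delta-\frac12x\cdot\nabla+|A|^2$. We recall from \cite{CM} that, for constant $y$,
\begin{equation}\label{eq:J}
J(y\cdot\nu)=0,\qquad JH=\tfrac12H,\qquad|A|\,J|A|=\tfrac12|A|^2+|\nabla A|^2-|\nabla|A||^2 .
\end{equation}
The next lemma is essentially due to Colding--Minicozzi \cite{CM} and, in the singular case, Zhu \cite{Zhu}.

\begin{lemma}[Instability]\label{lemm:eigen}
If $V$ is almost smooth and non-generic, then $\omega(\reg V)>\frac12$.
\end{lemma}
\begin{proof}
Suppose that $\omega\le\frac12$. Then there is $\varphi>0$ on $\reg V$ with $J\varphi\le\frac12\varphi$ \cite{FCS}. With \eqref{eq:J}, integration by parts gives, for $\xi\in\Lip_c(\reg V)$,
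\[
\int\Big(\varphi^2\big|\nabla(|A|\xi/\varphi)\big|^2+\big(|\nabla A|^2-|\nabla|A||^2\big)\xi^2\Big)\gamma\le\int|A|^2|\nabla\xi|^2\gamma .
\]
The singular set has zero capacity. So $\omega<\infty$ implies $\int|A|^2\gamma<\infty$, and $\int_{B_r(x)}|A|^2\le Cr^{n-2}$ for small $r$, locally uniformly in $x$. Since $\dim\sing V\le n-7$, there are cutoffs $\xi\to1$ for which the right side tends to zero. Thus $|A|$ is a constant multiple of $\varphi$, and $|\nabla A|=|\nabla|A||$.

As $V$ is not a hyperplane, $|A|>0$ and $\nabla A=d\log|A|\otimes A$. So $A/|A|$ is parallel. If its rank is at least two, the Codazzi equations force $\nabla A=0$, and $V$ is a round sphere or cylinder. If its rank is one, its kernel is a fixed $(n-1)$-plane along which $V$ is invariant. Then $V$ is smooth, and it splits off an embedded shrinking curve, which is a line or a circle \cite{AL}. Each case is a contradiction.
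\end{proof}

Define the \emph{spine} of $V$ by
\[
\spine V=\{(y,t)\in\RR^{n+1}\times\RR:\ y\cdot\nu\equiv0\text{ and }tH\equiv0\text{ on }\reg V\}.
\]
If $y\cdot\nu\equiv0$, then $V$ is invariant under translation by $y$. So for non-generic $V$ the spine is $E\times\{0\}$ with $\dim E\le n-2$, unless $V$ is a cone. For a non-flat cone it is $E\times\RR$ with $E\subset\sing V$, so $\dim E\le n-7$. In both cases,
\begin{equation}\label{eq:spine}
P_2\cap\spine V\text{ is covered by }C(n)\eta^{-(n-2)}\text{ parabolic balls of radius }\eta\le1 .
\end{equation}

For disjoint smooth flows $N,N'$ let $d(x,t)$ be the distance from $x\in N_t$ to $N'_t$, and put
\[
D(r)=\inf_{N\cap P_r}d .
\]
Balls are centered at the spacetime origin. Note that $D$ is nonincreasing in $r$.

\begin{lemma}[Separation near a non-generic shrinker]\label{lemm:block}
Let $\cK$ be a compact set of non-generic almost smooth shrinkers. There is $\beta>1$ such that every sufficiently small $\eta$ admits $\delta>0$ with the following property. If
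\[
\dist(N_{-1},\cK\times\RR)\le\delta,\qquad\Theta_N(0,1/\delta)-\Theta_N(0,\delta)\le\delta,\qquad D(1)\le\delta,
\]
then $D(\eta)\ge\eta^{-\beta}D(1)$.
\end{lemma}
\begin{proof}
By Allard's theorem, $\omega$ is lower semicontinuous on $\cK$. By Lemma \ref{lemm:eigen} we can fix $1<\beta<\beta'<2\inf_\cK\omega$. Suppose the claim fails for $\eta=\eta_i\to0$, with $\delta_i$ as small as we like. Define $h_i$ by $e^{-h_i}=2\eta_i^2$. Along a subsequence, the rescaled flows of $N^i$ converge to some $V\times\RR$ with $V\in\cK$, uniformly for $\tau\in[0,h_i]$. The convergence is smooth on compact subsets of $\Sigma=\reg V\times\RR$.

Given $\eps>0$, choose a compact $\Omega'\subset\Sigma$ with $\int_{\Sigma\setminus\Omega'}e^{-|x|^2/12}<\eps$. Choose a compact connected smooth domain $\Omega\subset\Sigma$, containing $\Omega'$ in its interior, with $\omega(\Omega)>\beta'/2$. There is a smooth $\varphi\le\frac12$ on $\Omega$ such that
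\[
J\varphi>\tfrac{\beta'}2\varphi\ \text{ on }\Omega,\qquad\varphi<0\ \text{ on }\partial\Omega,\qquad\varphi>0\ \text{ on }\Omega' .
\]
To obtain it, subtract from the first Dirichlet eigenfunction a small multiple of a positive function that equals $1-C\dist(\cdot,\partial\Omega)^2$ near $\partial\Omega$, with $C$ large.

Fix $\tau_0>0$ with $e^{-\tau_0/2}\Omega\subset B_{1/2}$. The linearized rescaled flow is $\partial_\tau v=(J+\frac12)v$. So for large $i$, the normal graphs of
\[
\pm D(1)\,e^{(1+\beta')(\tau-\tau_0)/2}\varphi
\]
over the rescaled $N^i$, restricted to $\{\varphi\ge0\}$, are strict barriers on $[\tau_0,h_i]$. The quadratic errors are negligible because $D(1)\le\delta_i$. At time $\tau_0$ the flow $N'$ avoids the region between the two graphs, and their boundary lies on $N^i$. So $N'$ avoids this region until time $h_i$. In unscaled terms,
\[
d\ge c\,\eta^{-\beta'}D(1)\quad\text{at time $-2\eta^2$, on the part of $N^i$ corresponding to }\Omega',
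\]
with $c$ independent of $i$.

Let $L=\log(c\eta^{-\beta'})$ and $f=\big(1-L^{-1}\log(d/D(1))\big)_+$. Then $f\le1$ on $P_1$, and $\Box f\le0$ by Lemma \ref{lemm:distance}. For $t\ge-2\eta^2$, the function
\[
\big(f-2|x|^2-4m(t+2\eta^2)\big)_+
\]
is a subsolution in $B_1$ that vanishes near $\partial B_1$. Extend it by zero and apply \eqref{eq:mono}, centered at any $Y\in N^i\cap P_\eta$. This gives $f(Y)\le C\eta^2+C\eps$. Hence $\log(D(\eta)/D(1))\ge(1-C\eps)L$ for large $i$. For small $\eps$ and large $i$ this exceeds $\beta\log(1/\eta)$, a contradiction.
\end{proof}

\section{The non-generic singular set}\label{sec:main}

We can now state the main theorem.

\begin{theorem}\label{theo:main}
Let $n\ge2$, and let $(M_s)_{|s|<1}$ be a local foliation by closed embedded hypersurfaces in $\RR^{n+1}$. For almost every $s$ there is a cyclic unit-regular integral Brakke flow $\cM_s$ starting from $M_s$ such that:
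\begin{enumerate}
\item if $n\le4$, then $\singng\cM_s=\emptyset$;
\item if $n\ge5$, then $\cH_P^{n-4}(\singng\cM_s)=0$.
\end{enumerate}
In particular, $\dim\sing\cM_s\le n-1$ in every dimension.
\end{theorem}

We use the flows of Section \ref{sec:mult}. Let $\cZ=\bigcup_s\singng\cM_s$, where the union is over those $s$ for which $\cM_s$ was constructed. A point $X\in\cZ$ belongs to $\cM_{u(X)}$, and densities and rescalings at $X$ refer to that flow. At such a point, the sets $\cK$ of Theorem \ref{theo:mult} consist of non-generic shrinkers. The theorem follows from two propositions, modeled on \cite{CMS}.

\begin{proposition}[H\"older estimate]\label{prop:holder}
For each $X\in\cZ$ there are $\alpha,C>0$ such that $|u-u(X)|\le Cr^{2+\alpha}$ on $P_r(X)$ for all $r>0$.
\end{proposition}

\begin{proposition}[Dimension estimate]\label{prop:dim}
We have $\dim\cZ\le n-2$.
\end{proposition}

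\begin{proof}[Proof of Theorem \ref{theo:main} using Propositions \ref{prop:holder} and \ref{prop:dim}]
Write $\cZ$ as a countable union of sets $\cZ'$ on which $\alpha$ and $C$ are uniform. Let $p=\max\{n-4,0\}$. Since $p+2+\alpha>n-2$, we can cover $\cZ'$ by subsets $Z_i$, of diameters at most $r_i$, with $\sum r_i^{p+2+\alpha}$ arbitrarily small. Each $u(Z_i)$ lies in an interval $I_i$ of length $Cr_i^{2+\alpha}$. So
\[
\int\sum_ir_i^p\,1_{I_i}(s)\,ds
\]
is arbitrarily small. By Fatou's lemma, $\cH_P^p(\cZ'\cap\{u=s\})=0$ for almost every $s$. When $p=0$, this says that the set is empty. Finally, the generic singular points have dimension at most $n-1$ by White's stratification theorem \cite{WhiteStrat}.
\end{proof}

\begin{corollary}[Finitely many singularities]\label{coro:finite}
Let $2\le n\le4$. The closed embedded hypersurfaces in $\RR^{n+1}$ whose flow has only generic singularities form an open dense set in the $C^\infty$ topology, and their flows are unique. Every closed embedded hypersurface has arbitrarily small $C^2$ perturbations whose flow has finitely many singular points.
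\end{corollary}
\begin{proof}
Density is Theorem \ref{theo:main}. By \cite{BL,HW}, a flow with only generic singularities is unique, and nearby flows have only generic singularities; see \cite[\S\S1--2]{DHS}. By \cite[Theorem 1]{DHS}, its initial hypersurface has arbitrarily small $C^2$ perturbations whose flows have finitely many singular points, all spherical or nondegenerate cylindrical.
\end{proof}

It remains to prove the two propositions.

\begin{proof}[Proof of Proposition \ref{prop:holder}]
Let $s=u(X)$, and translate $X$ to the origin. Take $\cK_1$ from Theorem \ref{theo:mult} with $\sigma=\frac12$, and let $\beta>1$ be its exponent in Lemma \ref{lemm:block}. Set $\alpha=(\beta-1)/4$, and take $\cK_2$ with $\sigma=\alpha/2$. Fix $\eta$ and $\delta$ for which Lemma \ref{lemm:block} applies to both sets. Let $r_i=r_0\eta^i$ with $r_0$ small.

Consider the indices $i$ for which $\cM_s\times\RR$, at scale $r_i$, satisfies the first two hypotheses of the lemma with strict inequality. By \eqref{eq:slow}, they have lower density at least $\frac12$ for $\cK_1$, and at least $1-\frac\alpha2$ for $\cK_2$.

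Let $Y\in P_r$ with $r$ small. By symmetry assume that $u(Y)=s+2\Delta$ with $\Delta>0$. Apply the lemma to $N=N^{\eps_j,s}$ and $N'=N^{\eps_j,s+\Delta}$, with $j$ large depending on $Y$. The gradient bound for $U^{\eps_j}$ gives $d\ge\Delta/C_0$. Both flows meet $P_r$. By comparison with spheres, both meet $B_{Cr}$ at time $-2r^2$, so $D(Cr)\le2Cr$.

Let $I$ be the last index with $r_I\ge2Cr/\delta$. Then $D(r_i)\le2Cr\le\delta r_i$ for $i\le I$. From $r_i$ to $r_{i+1}$, the quantity $D$ never decreases. It gains a factor of at least $\eta^{-1}$ at the indices belonging to $\cK_2$, and at least $\eta^{-\beta}$ at those belonging to $\cK_1$. Since
\[
\big(1-\tfrac\alpha2\big)+\tfrac12(\beta-1)>1+\alpha,
\]
we obtain $2Cr\ge D(r_I)\ge\eta^{-(1+\alpha)I}\Delta/C_0$ when $r$ is small. Thus $\Delta\le Cr^{2+\alpha}$. Larger $r$ are covered by the boundedness of $u$.
\end{proof}

The last step in the next proof is taken from \cite{CCMSlow}.

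\begin{lemma}[Concentration along the spine]\label{lemm:flat}
Let $X\in\cZ$, let $\cK$ be a compact set of almost smooth tangent flows at $X$, and let $\eta>0$. For all small $\delta$ the following holds. Suppose that $r\le\delta^2$ and $\dist(\cM^X(-2\log r),\cK)\le\delta$. Then there is $V\in\cK$ such that every $Y\in\cZ\cap P_r(X)$ with
\[
\Theta(Y,r/\delta)-\Theta(Y)\le\delta
\]
lies within distance $\eta r$ of $X+\spine V$.
\end{lemma}
\begin{proof}
Otherwise there are $\delta_i\to0$ and scales $r_i$ at which the rescalings converge to some $V\in\cK$, and points $Y_i$ violating the conclusion for this $V$. Dilate by $1/r_i$ about $X$. Along a subsequence, $Y_i\to(y,t')\notin\spine V$. By the density hypothesis, the flows $\cM_{u(Y_i)}$ converge for $t<t'$ to $y+\sqrt{t'-t}\,V'$, where $V'\ne0$ is $1$-stationary.

We claim that, for one choice of unit normal $\nu$, this limit lies weakly on the $\nu$-side of $\sqrt{-t}\,V$ in $\sqrt{-t}\,B$. Here $B$ is any small ball about a regular point of $V$, and $t<\min\{0,t'\}$. This is clear if $u(Y_i)=u(X)$ for all $i$. Otherwise we may assume that $u(Y_i)>s=u(X)$. For $j$ large depending on $i$, the relevant part of $\cM_{u(Y_i)}$ lies in $\{U^{\eps_j}>s\}$. The dilated flows $N^{\eps_j,s}$ converge smoothly near the regular part of $\sqrt{-t}\,V\times\RR$, which is connected. So the limit of the normals $DU^{\eps_j}/|DU^{\eps_j}|$ serves as $\nu$.

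Letting $t\to-\infty$, we see that $V'$ lies on the $\nu$-side of $V$ in each $B$. By the Frankel property and Theorem \ref{theo:Wic}(3), $\supp V'$ meets $\reg V$. A stationary varifold touching a smooth minimal hypersurface from one side contains it locally \cite{SW}. So $\reg V\subset\supp V'$. Therefore, for small $\eps=|t|^{-1/2}$, the set
\[
\eps y+\sqrt{1+\eps^2t'}\,\reg V
\]
lies on the $\nu$-side of $V$ in each $B$.

At first order in $\eps$ this gives $y\cdot\nu\ge0$. By \eqref{eq:J}, either $y\cdot\nu\equiv0$, or it is positive and $\omega\le0$. Lemma \ref{lemm:eigen} excludes the latter, so $V$ is invariant in the direction $y$. The second order now gives $t'\,x\cdot\nu=-2t'H\ge0$. If this function were nonzero, then $\omega\le\frac12$ by \eqref{eq:J}. So $(y,t')\in\spine V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
We count good and bad scales, in the spirit of \cite{CHN}. Fix $\sigma>0$, and let $\eta$ be a small power of $\frac12$. Divide spacetime into nested parabolic cubes, those of generation $i$ having side $\eta^i$ and duration $\eta^{2i}$. Each cube has $\eta^{-(n+3)}$ children. Put $r_i=(n+2)\eta^i$.

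For $X\in\cZ$, take $\cK$ from Theorem \ref{theo:mult} and a rational $\delta$ from Lemma \ref{lemm:flat}. Using \eqref{eq:slow}, split $\cZ$ into countably many bounded sets $\cZ'$, each with common values of $\delta$, $i_0$ and $I_0$, such that for all $X\in\cZ'$:
\begin{itemize}
\item $r_{i_0}\le\delta^2$ and $\Theta(X,r_{i_0}/\delta)-\Theta(X)\le\delta$;
\item for every $I\ge I_0$, at least $(1-2\sigma)I$ indices $i\in[i_0,I)$ satisfy
\[
\dist(\cM^X(-2\log r_i),\cK)\le\delta .
\]
\end{itemize}
For these indices, Lemma \ref{lemm:flat} and \eqref{eq:spine} show that the cube of generation $i$ containing $X$ has at most $C(n)\eta^{-(n-2)}$ children meeting $\cZ'$.

Give mass one to each cube of generation $0$ that meets $\cZ'$. Repeatedly divide the mass of a cube equally among its children that meet $\cZ'$. For $I\ge I_0$, every cube of generation $I$ meeting $\cZ'$ then has mass at least
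\[
\big(C(n)\eta^{-(n-2)}\big)^{-I}\,\eta^{2\sigma(n+3)I}.
\]
This bounds the number of such cubes, and gives
\[
\dim\cZ'\le n-2+2\sigma(n+3)+\frac{\log C(n)}{\log(1/\eta)} .
\]
The same bound holds for $\cZ$. Let $\sigma,\eta\to0$.
\end{proof}

\appendix

\section{Two-point computations}\label{app:two-point}

Let $x$ and $y$ lie on smooth flows, with orthonormal tangent frames $e_i$ and $v_i$. Put $\partial_i=\nabla^x_{e_i}+\nabla^y_{v_i}$ and $\mathcal L=\partial_t-\sum_i\partial_i^2$, computed in normal coordinates. For $z=y-x$ and $\nu=\nu(x)$,
\[
\mathcal Lz=0,\qquad\partial_iz=v_i-e_i,\qquad\mathcal L\nu=|A|^2\nu,\qquad\partial_i\nu=-Ae_i .
\]
At a local minimum of a function $Z(x,y,t)$ we have $\mathcal LZ\le0$.

\begin{proof}[Proof of Proposition \ref{prop:k}]
The quotient in \eqref{eq:k} extends smoothly to the diagonal in polar coordinates about $x$, with value $\pm A(e,e)$ in the direction $e$. Only points with $|y-x|\le2/k_0$ matter. So $k^\pm$ is locally a supremum of functions with uniform $C^2$ bounds. It is therefore semiconvex, and it suffices to prove the inequality at points of twice differentiability.

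Let $P^\pm=\frac98k^\pm\mp A>0$. We will show that
\begin{equation}\label{eq:one-side}
\Box k^\pm\le C|A|^3-\tfrac54\big\langle(P^\pm)^{-1}\nabla k^\pm,\nabla k^\pm\big\rangle .
\end{equation}
Since $P^++P^-=\frac98k$, adding the two inequalities and using Cauchy--Schwarz gives $\Box k\le C|A|^3-\frac{10}9|\nabla k|^2/k$. This is the proposition.

Consider $k^+$, and write $P=P^+$. Where $k^+=k_0$ the function has a minimum, and \eqref{eq:one-side} is clear. Elsewhere, it suffices to prove \eqref{eq:one-side} for each smooth $\Phi$ touching $k^+$ from above. Scale so that $\Phi=1$ at the point of contact. Then $A\le1$ there.

\emph{Case 1: the supremum is attained at some $y\ne x$.} Let $\zeta=z\cdot\nu$ and $Q=\frac12(|z|^2+\zeta^2)$. Then $Z=\Phi Q-\zeta$ has a local minimum equal to zero. At that point $\zeta=Q\in(0,1]$. Set $q=1-Q$, and choose $e_1$ so that $z=pe_1+Q\nu$ with $p\geq0$. Then $p^2=2qQ\le\frac12$. Put
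\[
b=\sqrt{1-p^2},\qquad c=\frac{1-2q}{b},\qquad a=1-qA_{11}\ge Q .
\]
The first derivatives of $Z$ vanish. So
\[
Q\nabla\Phi=p\,(1-qA)e_1,
\]
and the vector $pe_1+(1-2q)\nu$, of length $b$, is normal to $N_t$ at $y$. Take $v_1=ce_1-(p/b)\nu$ and $v_i=e_i$ for $i\ge2$. Then
\begin{align*}
\partial_i\zeta&=-p\,(b^{-1}\delta_{i1}+A_{1i}),&\mathcal L\zeta&=Q|A|^2-2(1-c)A_{11},\\
\partial_iQ&=-p\,\big((1+b^{-1})\delta_{i1}+QA_{1i}\big),&\mathcal LQ&=-2(1-c)+Q\,\mathcal L\zeta-\textstyle\sum_i(\partial_i\zeta)^2 .
\end{align*}
The inequality $\mathcal LZ\le0$ becomes
\begin{align*}
Q\,\Box\Phi&\le2\textstyle\sum_i\Phi_i\,\partial_iQ+2(1-c)a+qQ|A|^2+\sum_i(\partial_i\zeta)^2\\
&=-4qa-2a(b^{-1}-1)+p^2|b^{-1}e_1+Ae_1|^2\\
&\qquad-2p^2\langle(1-qA)e_1,Ae_1\rangle+qQ|A|^2 .
\end{align*}
We have $0\le b^{-1}-1\le p^2$, and
\[
p^2b^{-2}-2(b^{-1}-1)=(b^{-1}-1)^2\le qQ .
\]
Therefore
\[
\Box\Phi\le-\frac{4qa}Q+q+Cq(|A|+|A|^2).
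\]
Next, $P\ge\frac18$ and $0\le1-qA\le P+Q|A|$, and these matrices commute. So
\[
\langle P^{-1}\nabla\Phi,\nabla\Phi\rangle=\frac{2q}Q\big\langle P^{-1}(1-qA)^2e_1,e_1\big\rangle\le\frac{2qa}Q+Cq(|A|+|A|^2).
\]
Using $a\ge Q$, we conclude that
\[
\Box\Phi+\tfrac54\langle P^{-1}\nabla\Phi,\nabla\Phi\rangle\le q\big(-\tfrac12+C|A|+C|A|^2\big)\le C|A|^3 .
\]

\emph{Case 2: the supremum is attained on the diagonal, in the direction $e_1$.} Then $B=\Phi-A$ is nonnegative nearby, and $Be_1=0$ at the point. So $\Phi_i=\nabla_iA_{11}$. At distance $r$ along the geodesic with velocity $\pm e_1$, the quotient in \eqref{eq:k} is $1\pm\frac r3\nabla_1A_{11}+O(r^2)$. Hence $\Phi_1=0$, and the Codazzi equations give $(\nabla_1B)e_1=-\nabla\Phi$.

Extend $e_1$ to a vector field $E$ with $\nabla_1E=Y:=P^{-1}\nabla\Phi$ and $\nabla_iE=0$ for $i\ge2$ at the point. The function $\langle BE,E\rangle$ has a minimum there. Since $\Box A=|A|^2A$, $B\le P$ and $|A|\ge1$,
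\[
\Box\Phi\le|A|^2-4\langle\nabla\Phi,Y\rangle+2\langle BY,Y\rangle\le|A|^3-2\langle P^{-1}\nabla\Phi,\nabla\Phi\rangle .\qedhere
\]
\end{proof}

The following is a version of the separation inequality in \cite{BK}.

\begin{lemma}[Distance between flows]\label{lemm:distance}
For disjoint smooth flows $N$ and $N'$, the function $d=\dist(\cdot,N_t')$ on $N$ satisfies $\Box\log d\ge0$ weakly.
\end{lemma}
\begin{proof}
The function $d$ is locally semiconcave, so it suffices to consider a smooth $\Phi$ touching it from below at $x$. Let $y$ be a nearest point of $N'_t$, and let $\vartheta\in[0,\frac\pi2]$ be the angle between the two tangent planes. Choose frames with $v_i=e_i$ for $i\ge2$ and $v_1\cdot e_1=\cos\vartheta$. Since $z\perp T_yN'_t$, we have
\[
|\nabla\Phi|=\sin\vartheta,\qquad\Box\Phi\ge\mathcal L|z|=-\frac{(1-\cos\vartheta)^2}{d}.
\]
Hence $d^2\,\Box\log\Phi\ge\sin^2\vartheta-(1-\cos\vartheta)^2\ge0$.
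\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} U. Abresch and J. Langer, \emph{The normalized curve shortening flow and homothetic solutions}, J. Differential Geom. 23 (1986).
\bibitem{Andrews} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).
\bibitem{ALM} B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).
\bibitem{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem{BL} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.
\bibitem{Brendle} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015).
\bibitem{CHN} J. Cheeger, R. Haslhofer and A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. 23 (2013).
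\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024).
\bibitem{CCMSlow} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data}, Duke Math. J. 173 (2024).
\bibitem{Revisiting} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Revisiting generic mean curvature flow in $\RR^3$}, arXiv:2409.01463.
\bibitem{CCS} O. Chodosh, K. Choi and F. Schulze, \emph{Mean curvature flow with generic initial data II}, arXiv:2302.08409.
\bibitem{CMS} O. Chodosh, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data II}, arXiv:2309.03856.
\bibitem{CIM} T. Colding, T. Ilmanen and W. Minicozzi, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. IH\'ES 121 (2015).
\bibitem{CM} T. Colding and W. Minicozzi, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).
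\bibitem{DHS} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.
\bibitem{ES1} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991).
\bibitem{ES4} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature IV}, J. Geom. Anal. 5 (1995).
\bibitem{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).
\bibitem{HW} O. Hershkovits and B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. 73 (2020).
\bibitem{Huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{Ilmanen} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
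\bibitem{IlmanenProblems} T. Ilmanen, \emph{Problems in mean curvature flow}, unpublished notes (2003).
\bibitem{MS} J. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\RR^n$}, Comm. Pure Appl. Math. 26 (1973).
\bibitem{SchoenSimon} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).
\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989).
\bibitem{WhiteStrat} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).
\bibitem{WhiteSize} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).
\bibitem{WhiteNature} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).
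\bibitem{WhiteLocal} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).
\bibitem{WhiteCyclic} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009).
\bibitem{WhiteSubsequent} B. White, \emph{Subsequent singularities in mean-convex mean curvature flow}, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).
\bibitem{Zhu} J. Zhu, \emph{On the entropy of closed hypersurfaces and singular self-shrinkers}, J. Differential Geom. 114 (2020).
\end{thebibliography}

\end{document}
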